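# The third term of the Brunet–Derrida expansion for Barak–Erdős graphs and for branching Brownian motion with selection

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $C(p)$ be the growth rate of the longest path in the Barak–Erdős graph, and let $\ell=\log(1/p)$. We prove that
$$C(p)=ep\Big(1-\frac{\pi^2}{2\ell^2}+\frac{3\pi^2\log \ell}{\ell^3}+O(\ell^{-3})\Big)\qquad(p\to0).$$
Mallein and Ramassamy proved the first two terms and predicted the third. Our proof covers a class of infinite-bin models and gives estimates that are uniform in the size of the graph. It also establishes the $3\log\log N$ correction to the speed of $N$-particle branching Brownian motion predicted by Brunet, Derrida, Mueller and Munier.

## 1. Introduction

### 1.1 The models and the best previous results

The *Barak–Erdős graph* on $\{1,\dots,n\}$ contains each directed edge $i\to j$, $i<j$, independently with probability $p$. Let $\mathcal L_n(p)$ be the number of edges of its longest path. Newman [14] proved that $\mathcal L_n(p)/n$ converges to a constant $C(p)$, and that $C(p)\sim ep$ as $p\to0$. Mallein and Ramassamy [10, Theorem 1.6] proved
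$$C(p)=ep\Big(1-\frac{\pi^2}{2\ell^2}+o(\ell^{-2})\Big),\qquad \ell=\log(1/p),\tag{1}$$
and predicted that the next term is $3e\pi^2p\,\ell^{-3}\log\ell$. They later showed that $C$ is analytic on $(0,1]$ [11]. To my knowledge, (1) is still the best result at $p=0$; see the survey [8].

The *infinite-bin model* [7] is defined by a probability $\mu$ on $\{1,2,\dots\}$. Start with infinitely many balls in bin $-1$ and none to its right. At each step, draw $\xi$ with law $\mu$ and add a ball one bin to the right of the $\xi$-th rightmost ball. Let $M_n$ be the rightmost occupied bin after $n$ steps. We use two known facts.

* $M_n/n$ converges a.s., hence in $L^1$, to a constant $v_\mu$ [10, Theorem 1.1].
* If $\mu(k)=p(1-p)^{k-1}$, then $M_n$ has the law of $\mathcal L_n(p)$, so $v_\mu=C(p)$ ([7]; see [10, Section 5]).

For $\mu$ uniform on $\{1,\dots,N\}$, Aldous and Pitman [2] proved $Nv_\mu\to e$, and [10] gives the analogue of (1).

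The *$N$-BBM* consists of $N$ standard Brownian particles on $\mathbb R$. Each splits in two at rate 1, and at each split the leftmost particle is removed. By the standard subadditivity argument [3, Proposition 2], the rightmost position divided by time converges a.s. and in $L^1$ to a constant $V_N$, which does not depend on the initial positions.

For such systems, the correction of order $(\log N)^{-2}$ to the speed was predicted by Brunet and Derrida [5]. It was first proved, for branching random walks, by Bérard and Gouéré [3]. Brunet, Derrida, Mueller and Munier [6] predicted that $\log N$ should be replaced by $\log N+3\log\log N$. Two results come close to this.

* For the noisy FKPP equation, Mueller, Mytnik and Quastel [13] obtained an error $O(\log\log N/\log^3N)$, without identifying its coefficient.
* Maillard [9] confirmed the prediction for the $N$-BBM on the time scale $\log^3N$, from a particular initial law. As he points out, this does not determine $V_N$.

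The prediction for $V_N$ is listed as open in [15]. The recent paper [16] quotes only the two-term expansion.

### 1.2 New results

Throughout the paper,
$$L=\log N+3\log\log N .$$

**Theorem 1.** As $p\to0$, with $\ell=\log(1/p)$,
$$C(p)=ep\Big(1-\frac{\pi^2}{2\ell^2}+\frac{3\pi^2\log \ell}{\ell^3}+O(\ell^{-3})\Big).$$
Moreover, $\mathbf E|\mathcal L_n(p)-nC(p)|=O(\ell+np\,\ell^{-3})$ uniformly in $n\ge1$.

So when $p\to0$ and $n\to\infty$ together, the three-term expansion holds in $L^1$ for $\mathcal L_n(p)/n$ if $np\gg\ell^4/\log\ell$. The two-term expansion holds if $np\gg\ell^3$, which includes the range anticipated in [10, Remark 1.7].

Theorem 1 is the case $N=1/p$, $\mu(k)=p(1-p)^{k-1}$ of the next result, which also covers the uniform law on $\{1,\dots,N\}$.

**Theorem 2.** There are absolute constants $K,N_0$ with the following property. Let $N\ge N_0$ be real, and let $\mu$ be a probability satisfying
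$$1-\frac{k-1}{N}\le N\mu(k)\le 1\qquad(k\ge1).\tag{2}$$
Then, for all $n\ge1$,
$$\Big|Nv_\mu-e\Big(1-\frac{\pi^2}{2L^2}\Big)\Big|\le \frac K{L^3},\qquad \mathbf E|M_n-nv_\mu|\le K\Big(L+\frac{n}{NL^3}\Big).$$

**Theorem 3.** As $N\to\infty$,
$$V_N=\sqrt2-\frac{\pi^2}{\sqrt2\,(\log N+3\log\log N)^2}+O\Big(\frac1{\log^3N}\Big).$$

We do not identify the coefficient of the term of order $L^{-3}$.

### 1.3 Method

The upper bounds use a Lyapunov function obtained by integrating a product functional, in the spirit of McKean [12], over translations. Its drift is bounded for every configuration, so no equilibrium estimate is needed.

The lower bounds use a strip of width $L$ and a sine weight, as in Berestycki, Berestycki and Schweinsberg [4]. The strip is recentred from time to time, as in [9]. We do not try to keep the population below $N$ with high probability. Instead we bound the weight lost to selection by a quadratic functional. We then show that one block of time $L^2$ makes this functional small on average during the next block, whatever the initial profile. This allows the argument to be iterated indefinitely.

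## 2. Preliminaries

From now on $N$ is large, and $K$ denotes absolute constants that may change from line to line. We write $A\lesssim B$ for $A\le KB$, and $A\asymp B$ if also $B\lesssim A$. Note that
$$e^L/N\asymp L^3.\tag{3}$$

A *configuration* is a finite multiset $X=\{x_1\ge x_2\ge\cdots\}$ of reals. We write $\langle X,f\rangle=\sum_kf(x_k)$, and $X+\delta$ for a translate. We write $X\preccurlyeq Z$ if $X$ has no more points than $Z$ in any half-line $[y,\infty)$. Equivalently, $|X|\le|Z|$ and $x_k\le z_k$ for all $k\le|X|$.

We treat two continuous-time systems together.

* **Model A.** The $k$-th rightmost particle gives birth at rate $N\mu(k)$ to a child one unit to its right. Here $\mu$ satisfies (2).
* **Model B.** There are at most $N$ particles. They move as independent Brownian motions with variance $2t$, and each gives birth at rate 1 at its own position. When a birth creates an $(N+1)$-th particle, the leftmost particle is removed.

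Model B with $N$ particles is the $N$-BBM multiplied by $\sqrt2$. The following coupling is standard [3, 9, 10].

**Lemma 4.** In either model, let $X\preccurlyeq Z$. The processes started from $X$ and $Z$ can be coupled so that the order persists. This remains true if particles of the first process are also killed on leaving a given linearly moving interval.

*Proof.* At time 0, and after each birth or killing, pair the $k$-th rightmost particles of the two systems for each $k$. Until the next such event, paired particles use the same birth clock and the same Brownian increments. Unpaired particles of the second system evolve independently. The order is preserved by the motion, by paired births, by births in the second system alone, by killings in the first, and by keeping the $N$ rightmost particles in both. ∎

In Model A the same proof allows $Z$ to be an infinite-bin configuration. It also shows that two infinite-bin models driven by the same moves stay ordered.

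Put $b=\pi/L$ and define the following parameters, where $h$ is the displacement at birth.

| | $h$ | $\psi(\theta)$ | $c$ | $a$ | $v$ |
|---|---|---|---|---|---|
| Model A | $1$ | $e^\theta$ | $e$ | $b\cot b$ | $e^a(\sin b)/b$ |
| Model B | $0$ | $1+\theta^2$ | $2$ | $\sqrt{1-b^2}$ | $2a$ |

In both models $\psi(1)=\psi'(1)=c$, and direct computation gives
$$\psi(a+ib)=v(a+ib),\qquad a=1+O(L^{-2}),\qquad v=c\Big(1-\frac{\pi^2}{2L^2}\Big)+O(L^{-4}).\tag{4}$$
Let
$$\varphi(x)=b^{-1}e^{a(x-L)}\sin(bx).$$
By (4), $\varphi(x+1)=v\varphi'(x)$ in Model A, and $\varphi''+\varphi=v\varphi'$ in Model B. Moreover,
$$\varphi(x)\asymp\min(x,L-x)\,e^{x-L}\ \text{ on }[0,L],\qquad \varphi\le0\ \text{ on }[L,L+1].\tag{5}$$

## 3. Upper bounds

**Proposition 5.** If $\mu(k)\le1/N$ for all $k$, then, with the parameters of Model A,
$$\mathbf E\,(M_n-L-vn/N)_+\lesssim ne^{-L}\qquad(n\ge1).$$

*Proof.* Since $v\varphi'(x)=\varphi(x+1)$, the function $\varphi$ increases on $[0,L-1]$. Define a nondecreasing Lipschitz function by
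$$w(x)=\begin{cases}0,&x\le0,\\ \varphi(x)/\varphi(L-2),&0\le x\le L-2,\\ 1+(x-L+2)/v,&x\ge L-2.\end{cases}$$
Let $Q=1-e^{-w}\le\min(w,1)$ and $\varepsilon=w(1)$. By (5), $\varepsilon\lesssim e^{-L}$. For $x\notin\{0,L-2\}$ we claim that
$$Q(x+1)\le vw'(x)+\varepsilon\mathbf 1_{(-1,0)}(x).\tag{6}$$
This is clear for $x<0$. For $0<x\le L-3$ we have $vw'(x)=w(x+1)$. For $x>L-3$ we have $vw'(x)\ge1$. This proves (6).

Let $x_1\ge x_2\ge\cdots$ be the positions of the balls after $n$ steps. For $y\ge0$ put
$$F_n(y)=\exp\Big(-\sum_kw(x_k-y)\Big).$$
The balls in bin $-1$ contribute nothing. The function $F_n$ is nondecreasing and Lipschitz, and equals 1 for $y\ge M_n$. A move of type $k$ multiplies $F_n(y)$ by $1-Q(x_k+1-y)$.

Let $\mathcal F_n$ be generated by the first $n$ moves. By (6) and $\mu(k)\le 1/N$, for almost every $y>0$,
$$\mathbf E[F_n(y)-F_{n+1}(y)\mid\mathcal F_n]\le\frac vNF_n'(y)+\varepsilon\sum_k\mu(k)\mathbf 1_{\{x_k<y<x_k+1\}}.$$
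Set $y_n=vn/N$ and $\Psi_n=\int_{y_n}^\infty(1-F_n(y))\,dy$. Integrating over $y>y_{n+1}$ gives
$$\mathbf E[\Psi_{n+1}\mid\mathcal F_n]\le\int_{y_{n+1}}^\infty(1-F_n(y))\,dy+\frac vN\big(1-F_n(y_{n+1})\big)+\varepsilon\le\Psi_n+\varepsilon,$$
because $1-F_n$ is nonincreasing. Since $\Psi_0=0$, we get $\mathbf E\Psi_n\le\varepsilon n$.

Finally, $1-F_n(y)\ge1-e^{-1}\ge\frac12$ for $0\le y\le M_n-L$. Hence $(M_n-L-y_n)_+\le2\Psi_n$. ∎

**Proposition 6.** With the parameters of Model B, $\sqrt2\,V_N\le v+KNe^{-L}$.

*Proof.* Let $x_*$ be the unique critical point of $\varphi$ in $(0,L)$, where $\varphi$ attains its maximum on $[0,L]$. Let $Q_0$ equal $0$ on $(-\infty,0]$, $\varphi/\varphi(x_*)$ on $[0,x_*]$, and $1$ on $[x_*,\infty)$. Put $Q_1=Q_0\mathbf 1_{(-\infty,x_*)}$. In the sense of distributions,
$$Q_0''+Q_1=vQ_0'+\varepsilon\delta_0,\qquad\varepsilon=\varphi'(0)/\varphi(x_*)\lesssim e^{-L}.$$

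Choose $\gamma\in(0,1)$ with $Q_0(x_*-\gamma)\ge\frac12$, and a smooth probability density $\eta$ supported in $[0,\gamma]$. Set $Q=Q_0*\eta$. On $(-\infty,x_*]$ we have $Q_1*\eta=Q$. On $(x_*,\infty)$ we have $Q_1*\eta\ge1-Q$, because $Q_1\ge1-Q_0$ on $[x_*-\gamma,\infty)$. Therefore, everywhere,
$$Q''+Q(1-Q)\le vQ'+\varepsilon\eta.\tag{7}$$

The function $Q$ is a smooth distribution function of a law on $[0,L+1]$. For a nonempty configuration $X$, put
$$F_X(y)=\prod_k\big(1-Q(x_k-y)\big),\qquad\Phi(X)=\int_{\mathbb R}\big(\mathbf 1_{\{y>0\}}-F_X(y)\big)\,dy.$$
Then $F_X$ is a distribution function, $\Phi(X)$ is its mean, and $|\Phi(X)-\max X|\le L+1$. As a function on $\mathbb R^N$, $\Phi$ is smooth with bounded first and second derivatives. Removing a particle does not increase $\Phi$. So the generator $\mathcal G$ of Model B satisfies
$$\mathcal G\Phi(X)\le\sum_k\int\big[Q''+Q(1-Q)\big](x_k-y)\prod_{l\ne k}\big(1-Q(x_l-y)\big)\,dy .$$
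By (7), the right side is at most $v\int F_X'+N\varepsilon=v+N\varepsilon$. Dynkin's formula gives $\mathbf E\Phi(X_t)\le\Phi(X_0)+(v+N\varepsilon)t$. Divide by $t$ and let $t\to\infty$. ∎

## 4. Moment estimates in a strip

In Sections 4 and 5 we treat both models at once and work **in the frame moving at speed $v$**. Set
$$T=L^2,\qquad r=\sqrt L,\qquad I=(-1,L+1).$$
By (4), $0\le(c-v)T\lesssim1$.

### 4.1 The free process

In the *free process*, particles have drift $-v$, and in Model B they also diffuse. Each gives birth at rate 1 at distance $h$ to its right, and none is removed. The trajectory of a particle before its birth is that of its ancestors.

For an open interval $O$, let $\mathcal X^O_t$ be the configuration of the particles whose trajectory stays in $O$ during $[0,t]$. Put $P^O_tf(x)=\mathbf E_x\langle\mathcal X_t^O,f\rangle$ and $P_t=P^I_t$.

We use three standard identities. First,
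$$\mathbf E_x\langle\mathcal X_t^{\mathbb R},e^{\theta\,\cdot}\rangle=e^{\theta x+t(\psi(\theta)-\theta v)}.\tag{8}$$
Second, let $W$ be a compensated Poisson process of rate $e$ in Model A, and a Brownian motion with variance $2t$ in Model B. Put $S_t=x+(c-v)t+W_t$. The many-to-one formula states that
$$P_t^Of(x)=e^{(c-v)t}\,\mathbf E\big[e^{x-S_t}f(S_t);\ S_s\in O\text{ for all }s\le t\big].\tag{9}$$
Third, summing over the time at which two trajectories separate gives
$$\mathbf E_x\big[\langle\mathcal X_t^O,f\rangle^2\big]=P^O_t(f^2)(x)+2\int_0^tP^O_s\big[P^O_{t-s}f(\cdot)\,P^O_{t-s}f(\cdot+h)\big](x)\,ds.\tag{10}$$

Define
$$d(x)=3+\min(x,L-x),\qquad e_\theta(x)=e^{\theta(x-L)},\qquad m=d\,e_1,\qquad q=e_{3/2}.$$
On $I$ we have $m^2\lesssim q\lesssim e_1$. On $[0,L]$ we have $\varphi\lesssim m$.

The index $j$ will range over the integers of $[0,L+2]$, so that the cells $(j-1,j]$ cover $I$. Put
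$$f_j=\mathbf 1_{(j-1,\infty)},\qquad A_j=(1+j)e^{L-j}.$$

**Lemma 7.** For $x\in I$ and $0\le t\le2T$,
$$P_t\mathbf 1_{(j-1,j]}(x)\lesssim(1+t)^{-3/2}m(x)\,d(j)e^{L-j},\tag{11}$$
$$P_tq(x)\lesssim(1+t)^{-3/2}m(x),\qquad P_tf_j(x)\lesssim(1+t)^{-3/2}m(x)A_j,\tag{12}$$
$$P_tm(x)\lesssim m(x),\tag{13}$$
$$P_te_\theta(x)\lesssim e_\theta(x)\quad\text{if }\tfrac34\le\theta\le1\text{ and }(1-\theta)^2t\le1.\tag{14}$$

*Proof.* Both $W$ and $-W$ satisfy, for $z\ge0$,
$$\mathbf P(W_s>-z\text{ for all }s\le t)\lesssim\frac{1+z}{\sqrt{1+t}},\qquad\sup_y\mathbf P(W_t\in[y,y+1])\lesssim\frac1{\sqrt{1+t}}.\tag{15}$$
The second bound is elementary for Poisson and Gaussian laws. For the first, we may assume $t\ge1$. Let $\tau$ be the exit time from $(-z,\sqrt t)$. Jumps have size at most 1, so optional stopping gives $\mathbf P(W_\tau\ge\sqrt t)\le(1+z)/\sqrt t$ and $c\,\mathbf E\tau=\mathbf EW_\tau^2\le(1+z)(1+\sqrt t)$. Markov's inequality for $\mathbf P(\tau>t)$ completes the bound.

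Fix an absolute constant $\kappa\ge1+2T(c-v)$. We use the usual three-piece argument for ballot estimates (see e.g. [1]). If $S$ stays in $I$ up to time $t$ and $S_t\in(j-1,j]$, then:

* $x+W_s\in(-\kappa,L+\kappa)$ for all $s\le t/3$;
* $j-(W_t-W_{t-s})\in(-2\kappa,L+2\kappa)$ for all $s\le t/3$;
* $W_{2t/3}-W_{t/3}$ lies in an interval of length $2\kappa$ determined by the increments over the first and last thirds.

By independence of increments, time reversal and (15), this event has probability $\lesssim d(x)d(j)(1+t)^{-3/2}$. With (9), this proves (11). Summing (11) over cells gives (12).

For (13), stop $x+W$ when it leaves $(-\kappa,L+\kappa)$. Then $x+W+\kappa+1$ and $L+\kappa+1-x-W$ are nonnegative martingales. If $S$ stays in $I$ up to time $t$, each of them is at least $d(S_t)-K$ at time $t$. Hence $\mathbf E[d(S_t);\,S\text{ stays in }I]\lesssim d(x)$, and (9) gives (13).

Finally, (14) follows from (8), since $\psi(\theta)-\theta v\lesssim(1-\theta)^2+L^{-2}$. ∎

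### 4.2 A cost functional

Call a configuration $X$ **good** if $X\subset[r,L-r]$ and $\langle X,\varphi\rangle=1$, and if in Model B also $|X|\le N$. By (5), a good configuration satisfies
$$\langle X,m\rangle\lesssim1,\qquad\langle X,e_1\rangle\lesssim1/r,\qquad|X|\lesssim e^L.\tag{16}$$

Let $g(x)=(3+x)e^{x-L}$. This function is increasing on $[-1,\infty)$, and $g\ge m$. For $X\subset I$ define
$$G(X)=\frac1N\sum_{k,l}g\big(\min(x_k,x_l)\big),\qquad H(X)=\langle X,q\rangle+G(X).$$
Both functionals increase under inclusion. The term $\langle X,q\rangle$ will control fluctuations, and $G$ will control the effect of selection. Sorting pairs by the cell containing their minimum gives, for any $y$,
$$G\big(X\cap(y,\infty)\big)\lesssim\frac1N\sum_{j>y}(1+j)e^{j-L}\langle X,f_j\rangle^2.\tag{17}$$

**Lemma 8.** Start the free process from a good configuration $X$. Then
$$\mathbf E\big[\langle\mathcal X^I_t,f_j\rangle^2\big]\lesssim A_j^2\qquad(0\le t\le2T),\tag{18}$$
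$$\mathbf E\,H(\mathcal X_t^I)\lesssim L^{-3}\qquad(T\le t\le2T).\tag{19}$$

*Proof.* The families of the initial particles are independent, so (10) gives
$$\mathbf E\big[\langle\mathcal X^I_t,f_j\rangle^2\big]\le\langle X,P_tf_j\rangle^2+\langle X,P_tf_j\rangle+2\int_0^t\Theta(s)\,ds,$$
where $\Theta(s)=\big\langle X,P_s[P_{t-s}f_j(\cdot)P_{t-s}f_j(\cdot+h)]\big\rangle$. By (12), (16) and $m^2\lesssim q$,
$$\langle X,P_tf_j\rangle\lesssim(1+t)^{-3/2}A_j,\qquad \Theta(s)\lesssim(1+s)^{-3/2}(1+t-s)^{-3}A_j^2.\tag{20}$$
Since $A_j\gtrsim1$, this proves (18).

Now let $T\le t\le2T$. Splitting the integral at $t/2$, (20) gives
$$\int_0^{t-L^{3/2}}\Theta(s)\,ds\lesssim A_j^2\Big(L^{-6}+L^{-3}\int_{L^{3/2}}^\infty u^{-3}\,du\Big)\lesssim L^{-6}A_j^2.$$
For the remaining times, take $\theta=1-L^{-3/4}$ and $B_j=e^{2\theta(L-j)}$. We have $f_j\lesssim B_j^{1/2}e_\theta$. So (14) gives $P_{t-s}f_j\lesssim B_j^{1/2}e_\theta$ whenever $t-s\le L^{3/2}$. Since $e_\theta^2\lesssim q$ on $I$, (12) gives $\Theta(s)\lesssim(1+s)^{-3/2}B_j$ for these $s$. Also $L^{-3}A_j\lesssim B_j$. Altogether,
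$$\mathbf E\big[\langle\mathcal X^I_t,f_j\rangle^2\big]\lesssim L^{-6}A_j^2+B_j.$$
Inserting this in (17) and using (3), we obtain
$$\mathbf E\,G(\mathcal X_t^I)\lesssim\frac{e^L}N\big(L^{-6}+e^{-2L^{1/4}}\big)\lesssim L^{-3}.$$
Finally, $\mathbf E\langle\mathcal X^I_t,q\rangle\lesssim L^{-3}$ by (12) and (16). ∎

## 5. The lower bound

### 5.1 One block

Fix a good configuration $X$. The *confined process* is Model A or B, started from $X$, with particles also killed on leaving $(0,L)$. Ranks are computed among the surviving particles.

We realise the confined process as a subset of $\mathcal X_t^{(0,L)}$ by *removing* particles together with their future descendants. In Model A, a child of the $k$-th rightmost confined particle is removed at birth with probability $1-N\mu(k)$, which is at most $(k-1)/N$ by (2). In Model B, the leftmost confined particle is removed when their number reaches $N+1$. Removed particles continue to evolve in the free process.

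Suppose the confined configuration is $Z$, and let $\rho\ge0$. Then
$$\sum_{\text{possible removals at positions }z>\rho}(\text{rate})\cdot g(z)\ \lesssim\ G\big(Z\cap(\rho-1,\infty)\big).\tag{21}$$
Indeed, in Model A the left side is at most $N^{-1}\sum_{k:\,z_k>\rho-1}(k-1)g(z_k+1)$, and $g(z_k+1)\lesssim g(\min(z_k,z_l))$ for each $l<k$. In Model B the left side vanishes unless $|Z|=N$ and $z_N>\rho$. In that case it equals $Ng(z_N)\le G(Z)$.

Let $J=[r+1,L-r-1]$, and let $Y$ be the confined configuration at time $T$ restricted to $J$. Put
$$U=\langle Y,\varphi\rangle,\qquad U^*=\langle\mathcal X_T^{(0,L)},\varphi\mathbf 1_J\rangle\ge U,\qquad R(X)=\int_0^T\mathbf E_X\,H\big(\mathcal X_s^{(0,L)}\big)\,ds.$$
We say that the block **succeeds** if $U\ge\frac12$, and **fails** otherwise.

**Lemma 9.** Uniformly over good $X$,
$$\mathbf EU^*\ge1-\frac KL,\qquad\operatorname{Var}U^*\lesssim L^{-3}+R(X),\qquad\mathbf E[U^*-U]\lesssim R(X),$$
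and $\mathbf P(\text{failure})\lesssim L^{-10}$.

*Proof.* For $\rho\in\{0,L^{1/4}\}$ let $U^*_\rho=\langle\mathcal X_T^{(\rho,L)},\varphi\mathbf 1_J\rangle$. Let $U_\rho$ be the part of this sum coming from confined particles. Thus $U_0^*=U^*$, $U_0=U$ and $U_\rho\le U$.

*Step 1: the mean.* By (4), $e^{(c-v)t+x-S_t}\varphi(S_t)$ is a martingale, being a constant multiple of the imaginary part of an exponential martingale. The process $S$ leaves $(\rho,L)$ either at the point $\rho$ or in $[L,L+1]$. Optional stopping, (5) and (9) therefore give
$$P_T^{(\rho,L)}\varphi(x)\ge\varphi(x)-K\rho\,e^{x-L}\qquad(x\in X).$$
By (11), the particles ending outside $J$ have expected total $\varphi$-weight at most
$$KL^{-3}\sum_{j:\,d(j)\le r+5}d(j)^2\lesssim(r/L)^3\le1/L.$$
Using (16), we conclude that
$$\mathbf EU_\rho^*\ge1-K\rho/r-K/L.\tag{22}$$

*Step 2: fluctuations.* Write $U_\rho^*=\sum_k\zeta_k$, where $\zeta_k\ge0$ is the contribution of the family of $x_k$. These variables are independent, and each is largest when $\rho=0$. By (13), $P_t^{(0,L)}(\varphi\mathbf 1_J)\lesssim m$ for $t\le T$. So (10) and (12) give
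$$\sum_k\mathbf E\zeta_k^2\lesssim L^{-3}+\int_0^T\langle X,P_s^{(0,L)}q\rangle\,ds\le L^{-3}+R(X).$$
This proves the variance bound.

The integrand is also $\lesssim\min\big((1+s)^{-3/2},1/r\big)$, by (12), by (14) with $\theta=1$, and by (16). Splitting the integral at $s=r^{2/3}$ gives
$$\sum_k\mathbf E\zeta_k^2\lesssim r^{-1/3}=L^{-1/6}.\tag{23}$$

*Step 3: selection.* Consider a particle counted in $U^*_\rho$ but not in $U_\rho$. Its ancestral line was removed at some time $s\le T$, at some position $z\in(\rho,L)$. By the branching property and (13), such a removal contributes at most $P_{T-s}(\varphi\mathbf 1_J)(z)\lesssim g(z)$ in conditional expectation. Summing over removals and applying (21), we get
$$\mathbf E[U^*_\rho-U_\rho]\lesssim\int_0^T\mathbf E\,G\big(\mathcal X_s^{(0,L)}\cap(\rho-1,\infty)\big)\,ds.$$
For $\rho=0$, the integral is at most $R(X)$. For $\rho=L^{1/4}$, the bounds (17), (18) and (3) give
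$$\mathbf E[U^*_\rho-U_\rho]\lesssim T\,\frac{e^L}N\sum_{j>\rho-1}(1+j)^3e^{-j}\lesssim L^{-10}.\tag{24}$$

*Step 4: failure.* Take $\rho=L^{1/4}$. Failure implies $U_\rho^*<\frac34$ or $U^*_\rho-U_\rho>\frac14$. The second event has probability $\lesssim L^{-10}$ by (24).

For the first, (22) gives $\mathbf EU^*_\rho\ge\frac78$. Chernoff's bound, with $e^{-u}\le1-u+u^2/2$ for $u\ge0$, gives for $z>0$
$$\mathbf P\big(U^*_\rho\le\mathbf EU^*_\rho-z\big)\le\exp\Big(-\frac{z^2}{2\sum_k\mathbf E\zeta_k^2}\Big).$$
By (23), for $z=\frac18$ this is at most $\exp(-L^{1/6}/K)\lesssim L^{-10}$. ∎

### 5.2 Recentring

We now define, as functions of $X$ and $Y$, a shift $\Delta\in[-1,1]$ and a new good configuration $X'$. On failure, set $\Delta=0$ and $X'=X$.

Suppose the block succeeds. If $U\le2$, let $Y'=Y$. If $U>2$, delete particles of $Y$ from the left until its $\varphi$-weight lies in $[\frac32,2]$, and call the result $Y'$. This is possible because $\varphi\le\frac12$ on $J$. In both cases, $U'=\langle Y',\varphi\rangle\in[\frac12,2]$.

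On $[r,L-r]$ we have
$$(\log\varphi)'(x)=a+b\cot(bx)=1+O(1/r).\tag{25}$$
Hence $\delta\mapsto\log\langle Y'-\delta,\varphi\rangle$ has derivative $-1+O(1/r)$ on $[-1,1]$. Since $|\log U'|\le\log2<1$, this function vanishes at a unique point $\Delta\in[-1,1]$, and
$$|\Delta-\log U'|\lesssim|U'-1|/r.\tag{26}$$
The configuration $X'=Y'-\Delta$ is good.

**Lemma 10.** Uniformly over good $X$,
$$\mathbf E\Delta\ge-K\big(L^{-1}+R(X)\big),\qquad\mathbf E[R(X');\ \text{success}]\lesssim L^{-1}.$$

*Proof.* Let $\chi(s)=s-2s^2$ for $s\le\frac14$, and $\chi(s)=\frac18$ for $s\ge\frac14$. This function is nondecreasing, is at least $s-2s^2$ on $\mathbb R$, and is 5-Lipschitz on $[-1,\infty)$. We claim that
$$\Delta\ge\chi(U-1)-K/L.$$
There are three cases.

* If $U<\frac12$, the right side is negative and $\Delta=0$.
* If $\frac12\le U\le\frac54$, then $U'=U$. With $s=U-1$, combine (26) with $\log(1+s)\ge s-s^2$ and $K|s|/r\le s^2+K^2/L$.
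* If $U>\frac54$, then $U'>\frac54$, so $\Delta\ge\log\frac54-K/r\ge\frac18$.

By the claim, the properties of $\chi$, and the bound $\mathbf EU^*\ge1-K/L$,
$$\begin{aligned}\mathbf E\Delta&\ge\mathbf E\,\chi\big(U^*-\mathbf EU^*-K/L\big)-5\,\mathbf E[U^*-U]-K/L\\&\ge-2\operatorname{Var}U^*-5\,\mathbf E[U^*-U]-K/L.\end{aligned}$$
The first assertion now follows from Lemma 9.

For the second, let the free process continue after time $T$. Condition on the history $\mathcal F_T$ up to time $T$, and suppose the block succeeded. Consider the descendants of $Y'$ at time $T+s$ whose trajectories stay in $(\Delta,L+\Delta)$ during $[T,T+s]$. Translated by $-\Delta$, they have the law of $\mathcal X_s^{(0,L)}$ started from $X'$. Before translation they form a subset of $\mathcal X^I_{T+s}$, because $|\Delta|\le1$. The translation changes $q$ and $g$, and hence $H$, by at most a constant factor. Thus, on success,
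$$R(X')\lesssim\mathbf E\Big[\int_T^{2T}H(\mathcal X_t^I)\,dt\ \Big|\ \mathcal F_T\Big].$$
By (19), the right side has expectation $\lesssim TL^{-3}=L^{-1}$. ∎

### 5.3 Iteration

For a nonempty configuration $X$, let $\Gamma_t(X)$ be the expected rightmost position at time $t$ in the original, unconfined model started from $X$. Positions are still measured in the moving frame. We have $\Gamma_t(X+\delta)=\Gamma_t(X)+\delta$, and $\Gamma_t$ is monotone for $\preccurlyeq$ by Lemma 4.

Let $X_0$ consist of $\lceil1/\varphi(L/2)\rceil$ particles at a single point of $[L/2-1,L/2]$, chosen so that $\langle X_0,\varphi\rangle=1$. Such a point exists by (25). There are at most $e^{L/2}\le N$ particles, so $X_0$ is good.

**Proposition 11.** In both models, $\Gamma_{kT}(X_0)\ge-1-KkT/L^3$ for all integers $k\ge1$.

*Proof.* Let $X$ be good. By Lemma 4, couple the confined process below the unconfined process $(Z_t)$, both started from $X$. On success, $X'+\Delta\preccurlyeq Z_T$.

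In all cases $|Z_T|\ge|X|$. Hence $X-D\preccurlyeq Z_T$, where $D=L+(-\min Z_T)_+$. The unconfined process can also be realised inside a free process. So (8) with $\theta=-1$, together with (16), gives
$$\mathbf P(\min Z_T<-z)\le e^{KL^2-z}.$$
Thus $\mathbf ED^2\lesssim L^4$. By Cauchy–Schwarz and Lemma 9, $\mathbf E[D;\text{ failure}]\lesssim L^{-3}$. The Markov property now gives, for all $t\ge0$,
$$\Gamma_{t+T}(X)=\mathbf E\,\Gamma_t(Z_T)\ge\mathbf E\,\Gamma_t(X')+\mathbf E\Delta-KL^{-3}.\tag{27}$$

Iterate the transition $X\mapsto(X',\Delta)$ from $X_0$. This yields good configurations $X_1,X_2,\dots$ and shifts $\Delta_1,\Delta_2,\dots$. Since $\Gamma_0(X_k)\ge0$, (27) implies
$$\Gamma_{kT}(X_0)\ge\sum_{i=1}^k\big(\mathbf E\Delta_i-KL^{-3}\big).$$
We always have $\Delta_i\ge-1$. For $i\ge2$, use this bound when block $i-1$ fails, and the first part of Lemma 10 when it succeeds. This gives
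$$\mathbf E\Delta_i\ge-\frac KL-K\,\mathbf E\big[R(X_{i-1});\text{ block }i-1\text{ succeeds}\big]-\mathbf P(\text{block }i-1\text{ fails}).$$
Apply Lemma 9 and the second part of Lemma 10, conditionally on $X_{i-2}$. They show that $\mathbf E\Delta_i\ge-K/L=-KT/L^3$. Summing over $i$ proves the proposition. ∎

## 6. Proofs of the theorems

**Theorem 3.** Return to the fixed frame. The configuration $X_0$ is dominated by $N$ particles placed at $L$. So Lemma 4 and Proposition 11 give $\sqrt2\,V_N\ge v-KL^{-3}$. Proposition 6 and (3) give $\sqrt2\,V_N\le v+KL^{-3}$. Conclude by (4) with $c=2$. ∎

**Theorem 2.** Run the infinite-bin model at the jump times of a Poisson process of rate $N$. Its expected front position at time $t$ is $Nv_\mu t+o(t)$. By Lemma 4, it dominates Model A started from $|X_0|$ particles at $-1$, and this initial configuration is a translate of $X_0$. Proposition 11 therefore gives
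$$Nv_\mu\ge v-KL^{-3}.\tag{28}$$
Proposition 5 and (3) give $Nv_\mu\le v+KL^{-3}$. With (4), this proves the first assertion.

For the second, Proposition 5, (3) and (28) give
$$\mathbf E(M_n-nv_\mu)_+\lesssim L+\frac n{NL^3}.$$
The configuration after $n$ steps is dominated by the initial configuration translated by $M_n+1$. By monotonicity, the sequence $\mathbf EM_n+1$ is subadditive, so $\mathbf EM_n+1\ge nv_\mu$. The identity $|z|=2z_+-z$, applied to $z=M_n-nv_\mu$, completes the proof. ∎

**Theorem 1.** Take $N=1/p$ and $\mu(k)=p(1-p)^{k-1}$. Condition (2) holds by Bernoulli's inequality. Apply Theorem 2 with $L=\ell+3\log\ell$, and use
$$L^{-2}=\ell^{-2}-6\ell^{-3}\log\ell+O(\ell^{-4}\log^2\ell).\qquad∎$$
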